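\documentclass[11pt, reqno]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
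\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\Res}{Res}

\title{A Verlinde formula for one-dimensional sheaves on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stack of pure one-dimensional sheaves on a smooth projective surface is not quasi-compact, but positive powers of its determinant line bundle have finite dimensional cohomology. Halpern-Leistner asked whether their index obeys a Verlinde formula. We prove such a formula for every complex surface, every curve class and every level $k$. It is a sum over decompositions of the curve class into $k$ pieces, one for each $k$-th root of unity. Each term is an integral over Hilbert schemes of divisors, with an integrand given in closed form by the periods and the discriminant of a hyperelliptic curve. The formula holds in the Chow group of the Hilbert scheme of divisors, and it extends to all Atiyah--Bott classes. As applications, we compute the Euler characteristics of determinant line bundles on the moduli spaces of semistable one-dimensional sheaves on $\bP^2$ in every degree, and we give an elementary formula in terms of Seiberg--Witten invariants when $p_g>0$.
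\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g$. The index of the $k$-th power of the determinant line bundle is known for three moduli problems attached to $X$:
\begin{enumerate}
\item[(A)] On the Jacobian it is $k^g$.
\item[(B)] On the stack of vector bundles it is given by the Verlinde formula, a sum over sets of roots of unity. Teleman and Woodward \cite{TW} extended this to all Atiyah--Bott classes.
\item[(C)] On the stack of Higgs bundles the equivariant index is a sum over solutions of Bethe equations \cite{HL3, AGP}.
\end{enumerate}
A Higgs bundle is a pure one-dimensional sheaf on $T^*X$. Using non-abelian localization, Halpern-Leistner showed that the index is still finite when $T^*X$ is replaced by any smooth projective surface $S$ \cite[\S4.2]{HL}, and he asked for a formula \cite[\S1.2]{HL}. The proofs of (C) reduce to (B), using the projection to $X$ and the action of $\bC^*$. A general surface has neither.

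Answers were known for smooth moduli spaces on K3 and abelian surfaces, by deformation to Hilbert schemes of points \cite{EGL, GNY1, MO2}. They were also known in a number of cases on rational surfaces, where the genus of the curves or the level is small \cite{Da, Yu}. Wall-crossing formulas for such indices are developed in \cite{HL, KM}. To our knowledge, no formula for all degrees and levels was available even on $\bP^2$.

We show that the roots of unity of (B) persist on every surface, and that their multiplicities become curve classes. Our main results are the following:
\begin{itemize}
\item We give a closed formula for the pushforward of any determinant line bundle of positive level along the support morphism (Theorem \ref{T:main}). There is no hypothesis on the surface or the curve class, and reducible and non-reduced curves are included.
\item We extend the formula to all Atiyah--Bott classes (Theorem \ref{T:AB}).
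\item We deduce a residue formula for Le Potier's moduli spaces on $\bP^2$ (Corollary \ref{C:P2}), and a formula in Seiberg--Witten invariants for $p_g>0$ (Theorem \ref{T:SW}). The latter is a rank zero counterpart of the formulas conjectured in positive rank in \cite{GKW, GK}.
\end{itemize}
These results compute indices. We make no claim about individual cohomology groups.

\subsection{The universal series}\label{S:series}

Fix $k\ge1$ and let $\zeta_j=e^{2\pi \mathrm i j/k}$ for $0\le j<k$. Consider a number $\Lambda$ near $1$ and a polynomial $T=z^k+T_{k-1}z^{k-1}+\dots+T_1z+1$ near $z^k+1$. Then
\[ D(z)=T(z)^2-4\Lambda z^k \]
has two zeros in a small disc around each $\zeta_j$. Outside these discs let $Y(z)$ be the solution near $1$ of $z^kY+\Lambda/Y=T$. The periods
\[ x_j=\frac1{2\pi \mathrm i}\oint_{\zeta_j}\log Y\,\frac{dz}z \]
are local coordinates on the space of pairs $(\Lambda,T)$, and $\Lambda=e^{-\sum x_j}$. Write $\partial_i=\partial/\partial x_i$, and define $e_i(z)$ outside the discs by
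\[
d\log e_i=(1+2\partial_i\log Y)\frac{dz}z,\qquad
\lim_{z\to\infty}\frac{e_i}z\cdot\lim_{z\to0}ze_i=1,\qquad
e_i|_{x=0}=\Big(1-\frac z{\zeta_i}\Big)\Big(1-\frac{\zeta_i}z\Big).
\]
The continuation of $e_i$ takes the same value $\fq_{ij}$ at the two zeros of $D$ near $\zeta_j$. Thus $\log\fq_{ij}$ is a regularized period matrix of the double cover of the line defined by $\sqrt D$. Let $Q_{ij}$, $J$ and $\Delta$ be the constant multiples, with value $1$ at $x=0$, of the power series
\begin{equation}\label{E:units}
\frac{\fq_{ij}}{(1-e^{-x_i})^{\delta_{ij}}},\qquad
\cJ:=\det\frac{\partial(\log\Lambda,T_1,\dots,T_{k-1})}{\partial(x_0,\dots,x_{k-1})},\qquad
\frac{\Disc D}{\Lambda^k\prod_i(1-e^{-x_i})}.
\end{equation}
We will see that there is a series $F=O(x^3)$ with $\partial_i\partial_jF=-\log Q_{ij}$. For variables $c_1,c_2$ of degrees $1$ and $2$, put
\begin{equation}\label{E:Phi}
\Phi(x,c_1,c_2)=F\Big(x_0+\frac{c_1}2,\dots,x_{k-1}+\frac{c_1}2\Big)+\frac{c_2}2\log J(x)+\frac{c_1^2-2c_2}{24}\log\Delta(x).
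\end{equation}

\subsection{Statements of main results}

Let $S$ be a smooth projective complex surface, let $\beta\in H^2(S,\mathbb Z)$, and put $g(\beta)=1+\beta(\beta+K_S)/2$. Let $\cM_\beta$ be the derived stack of pure one-dimensional sheaves of class $\beta$ and arbitrary Euler characteristic. Let $\cE$ be its universal sheaf and $\supp:\cM_\beta\to\Div_\beta$ the support morphism to the Hilbert scheme of divisors. We write $\pi$ for any projection with fiber $S$. For $w\in K^0(S)$ of rank $k\ge1$ define
\[
\cL_w=\det R\pi_*(\cE\otimes w)^{-1},\qquad \ch(w)=ke^\xi-m,
\]
where $\xi=c_1(w)/k$ and $m\in A^2(S)_{\mathbb Q}$. When $w=k[\cO_S]$, this is the $k$-th power of the determinant line bundle of \cite{HL}.

For a decomposition $\beta=\beta_0+\dots+\beta_{k-1}$ into classes that are effective or zero, let $\Div_{\beta_\bullet}=\prod_j\Div_{\beta_j}$, and let $\add:\Div_{\beta_\bullet}\to\Div_\beta$ be the sum of divisors. Let $\cC_j\subset S\times\Div_{\beta_\bullet}$ be the universal divisors, and put
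\[
\rho(\beta_\bullet)=\prod_j\zeta_j^{-c_1(w)\beta_j}\,k^{g(\beta_j)-1}\prod_{i<j}|\zeta_i-\zeta_j|^{-2\beta_i\beta_j}.
\]
Finally, let $\tau:G_0(\Div_\beta)\to A_*(\Div_\beta)_\bC$ be the Riemann--Roch homomorphism.

\begin{thm}[Verlinde formula]\label{T:main}
With $x_j=c_1(\cO(\cC_j))$ and $c_a=c_a(S)$, one has
\begin{equation}\label{E:main}
\tau(R\supp_*\cL_w)=\sum_{\beta_\bullet}\rho(\beta_\bullet)\,\add_*\Big(\exp\pi_*\Big(m\sum_jx_j+\Phi\Big)\td(T^\vir)\cap[\Div_{\beta_\bullet}]^\vir\Big).
\end{equation}
In particular, $\chi(\cM_\beta,\cL_w)$ is the degree of the right-hand side.
\end{thm}

The virtual classes here are those of \cite{DKO}, which compute Seiberg--Witten invariants \cite{CK}. Over integral curves only the $k$ trivial decompositions contribute, and when $k$ divides $c_1(w)\beta$ their coefficients add up to the number $k^{g}$ of (A).

The Atiyah--Bott classes of \cite{HL} are linear combinations of classes
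\[ \cA_\nu=R\pi_*(f_\nu(\cE)\otimes V_\nu). \]
Here $V_\nu\in K^0(S)$, and $f_\nu=\psi^{l_1}\cdots\psi^{l_r}$ is a pointwise product of Adams operations with $l_a\neq0$. Put $d_\nu=\sum_a l_a$.

\begin{thm}\label{T:AB}
Let $\Psi(x,c_1,c_2,s)$ be the power series computed by the recursion of Proposition \ref{P:recursion} at $P=z^k$, $q=1$. It depends only on $k$ and the $f_\nu$. Then \eqref{E:main} holds for $\cL_w\otimes\exp(\sum s_\nu\cA_\nu)$ if $\Phi$ is replaced by $\Phi+\Psi(x,c_1,c_2,\hat s)$, where $\hat s_\nu=s_\nu\ch(V_\nu)\td(S)e^{-d_\nu\xi}$.
\end{thm}

When $p_g>0$ these indices usually vanish, and one should remove $H^2(\cO_S)$ from the obstruction theory. This is possible under the following condition.

\begin{hyp}\label{H:red}
No curve of class $\beta$ has its support contained in a canonical divisor.
\end{hyp}

This holds for every class on a K3 or abelian surface, and for every class of positive fiber degree on an elliptic surface. \emph{Under Hypothesis \ref{H:red}, Theorems \ref{T:main} and \ref{T:AB} also hold for the reduced stack $\cM^\red_\beta$ and the reduced classes $[\Div_{\beta_\bullet}]^\red$ of Section \ref{S:support}.} We prove both versions together.

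Let $M(d,n)$ be the moduli space of semistable one-dimensional sheaves on $\bP^2$ of degree $d$ and Euler characteristic $n$. If $kn+d\deg c_1(w)=0$, then $\cL_w$ descends to $M(d,n)$ \cite{LP}. In numerical formulas we identify $m$ with its degree.

\begin{cor}\label{C:P2}
For every such $w$ of rank $k\ge1$, the Euler characteristic $\chi(M(d,n),\cL_w)$ equals
\[
\sum_{d_0+\dots+d_{k-1}=d}\rho(d_\bullet)\Res_{x=0}\;e^{m\sum x_j}J^{3/2}\Delta^{1/8}\prod_{i,j}Q_{ij}^{-\frac12(d_i+\frac32)(d_j+\frac32)}\prod_j\frac{dx_j}{(1-e^{-x_j})^{\binom{d_j+2}2}}.
\]
\end{cor}

\subsection{The method and its sources}

We first use a $\Theta$-stratification to replace $\cM_\beta$ by a projective moduli space of sheaves with exactly $k$ sections. The index becomes the value at $u=0$, $q=1$ of a Laurent polynomial in torus weights $u$ and a variable $q$ recording the Euler characteristic. Torus localization computes this polynomial near $q=0$ in terms of a sum over partitions. We evaluate that sum to the order needed on a surface, and then continue analytically to $u=0$, $q=1$.

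Several of the ideas are borrowed. Marian and Oprea \cite{MO1} computed Verlinde numbers of curves by localization on Quot schemes. The passage from sheaves on a surface to Nekrasov's partition function follows \cite{EGL, Mo, GNY1, GNY2}. Lemma \ref{L:loop} is a case of Nekrasov's $qq$-character identity \cite{Ne}, and the appearance of a period matrix at leading order is an instance of Nekrasov's conjecture \cite{NO, NY}. The last two terms of \eqref{E:Phi} have the shape of the measure in the $u$-plane integral of Moore and Witten \cite{MW}. Our derivation of them adapts the genus one calculation for matrix models \cite{Ak, Ch, EKK}. We prove all the statements about the partition function that we use.

\subsection{Notation}

We work over $\bC$ and follow \cite{HL} for derived stacks and $\Theta$-strata. We put
\[
\chi=\frac{c_1^2+c_2}{12},\quad \sigma=\frac{c_1^2-2c_2}3,\quad \chi(\ell)=\chi+\frac{\ell(\ell+c_1)}2,\quad v_j=\beta_j+\frac{c_1}2,\quad v=\sum_jv_j,
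\]
so that $\chi(\beta_j)=v_j^2/2-\sigma/8$. We write $y=\log z$, a prime for $d/dy$, and $\theta_q=q\,\partial/\partial q$. The symbol $\oint_j$ denotes $1/2\pi\mathrm i$ times the integral around the $j$-th disc, and $\oint=\sum_j\oint_j$.

\section{From sheaves to pairs}

\subsection{The support morphism and quantization}\label{S:support}

We give $\Div_\beta$ its derived structure as an open substack of $\operatorname{Map}(S,\mathbb A^1/\mathbb G_m)$. It is quasi-smooth with tangent complex $R\pi_*\cO_\cC(\cC)$. The complex $\cE$ has rank $0$ and locally has a two-term free resolution. The stack of such complexes is smooth, so the canonical section of their determinant is defined over any derived base. This section defines $\supp$.

Following \cite{STV}, let $\cM_\beta^\red$ be the base change of $\det:\cM_\beta\to R\Pic(S)$ along the inclusion of the classical Picard stack. Define $\Div_{\beta_\bullet}^\red$ in the same way, using $\cO(\sum\cC_j)$. These are quasi-smooth if their obstruction spaces surject onto $H^2(\cO_S)$. By Serre duality, this asks that the maps
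\[ H^0(K_S)\to\Hom(E,E\otimes K_S),\qquad H^0(K_S)\to\textstyle\bigoplus_jH^0(K_S|_{C_j}) \]
be injective, which follows from Hypothesis \ref{H:red}. Reduction changes the class of the tangent complex by a trivial bundle and leaves the classical stack unchanged. For this reason the arguments below apply verbatim in the reduced case.

We use the following form of the quantization theorem. It is \cite[Prop.~2.1.4]{HL2}, combined with the computation of the weight of $\mathrm{ev}_1^!\cO$ in \cite[\S3.4]{HL}.

\begin{lem}\label{L:quant}
Let $\mathcal X$ be a quasi-smooth derived stack with affine diagonal, and let $\mathcal S$ be a closed $\Theta$-stratum. Along its center, let $\eta$ be the weight of the determinant of the positive weight part of $\mathbb L_{\mathcal X}$. If a perfect complex $\mathcal F$ has weights $<\eta$ along the center, then $R\Gamma(\mathcal X,\mathcal F)\cong R\Gamma(\mathcal X\setminus\mathcal S,\mathcal F)$.
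\end{lem}

\subsection{A stratification of the stack of pairs}

Fix an ample line bundle $H$ and let $G=H^{-N}$. The torus $\bT=(\bC^*)^k$, with characters $u_i$, acts on $\mathbf G=\bigoplus_iu_iG$. Let $\cM_{\beta,n}\subset\cM_\beta$ be the locus where $\chi(E)=n$. The stack of pairs $(E,s:\mathbf G\to E)$ is
\[ \cP_n=\operatorname{Spec}_{\cM_{\beta,n}}\operatorname{Sym}\big(R\Hom_\pi(\mathbf G,\cE)^\vee\big). \]
It is quasi-smooth because $\operatorname{Ext}^2(G,E)=0$. Let $\PT_n\subset\cP_n$ be the open substack where $\coker s$ is zero-dimensional. Its classical truncation is a projective scheme \cite{Lin}.

Let $\cA$ be a tensor product of complexes $R\pi_*(\mathcal B\otimes V)$, where $V$ is perfect on $S$ and $\mathcal B$ is a summand of a tensor product of copies of $\cE$ and $\cE^\vee$. Every monomial in the $\cA_\nu$ is a linear combination of such complexes.

\begin{prop}\label{P:pairs}
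For $N\gg0$, the equivariant pushforward
\[ \cI(q,u)=\sum_nq^n\,\big[R\supp_*(\PT_n,\cL_w\otimes\cA)\big] \]
is a Laurent polynomial in $q$ and a symmetric polynomial in the $u_i$, with coefficients in $G_0(\Div_\beta)$. Moreover $\cI(1,0)=[R\supp_*(\cM_\beta,\cL_w\otimes\cA)]$.
\end{prop}

\begin{proof}
Given a pair, let $E''$ be the quotient of $\coker s$ by its maximal zero-dimensional subsheaf, and let $E'=\ker(E\to E'')$. Denote their classes by $\beta''$ and $\beta'$. Call $(H\beta'',-\chi(E''))$ the \emph{type} of the pair, and order types lexicographically. The pairs of type $(0,0)$ form $\PT_n$. The image of $s$ is filtered by sheaves $G\otimes\cO_W$, where the subschemes $W$ have dimension $\le1$ and bounded degree. Hence $\chi(E')$ is bounded below. It follows that the types are well ordered, and that $\PT_n$ is empty for $n\ll0$.

For a type $\alpha=(d,-n'')$ with $d>0$, consider the relative Quot scheme of quotients of $\coker s$ of degree $d$ and Euler characteristic $n''$. It is proper over the classical stack of pairs. Its image contains all pairs of type $\alpha$, and only pairs of type $\ge\alpha$. A family of finite type contains only finitely many types. So the pairs of type $\geq\alpha$ form a closed subset, and those of type $\le\alpha$ form an open substack $\cP_{\le\alpha}$.

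Over $\cP_{\le\alpha}$, a non-empty fiber of the Quot scheme is the single point $E''$. It is reduced, because a zero-dimensional sheaf has no nonzero map to $E''$. Therefore the Quot scheme is a closed substack of $\cP_{\le\alpha}$. It is the classical truncation of an open and closed substack of $\operatorname{Filt}(\cP_{\le\alpha})$, namely that of the filtrations with subobject $(\mathbf G\to E')$ in weight $0$ and quotient $(0\to E'')$, with the given invariants, in weight $-1$. So it defines a $\Theta$-stratum, which descends to $\cP_{\le\alpha}/\bT$.

The tangent complex of $\cP_n$ has class $R\Hom(\mathbf G,E)-R\Hom(E,E)$. Its part of negative weight has weight $-1$ and rank
\[ \eta=k\chi(G,E'')-\chi(E',E'')=k\chi(E'')+kNH\beta''+\beta'\beta''. \]
The weight of $\cL_w$ is $\chi(E''\otimes w)=k\chi(E'')+c_1(w)\beta''$. The weights of $\cA$ are bounded by its total tensor degree. The unbounded terms $k\chi(E'')$ agree because the number of sections equals the level. Only finitely many classes $\beta''$ occur, so Lemma \ref{L:quant} applies to every stratum for one large $N$, independent of $n$.

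Apply the lemma over each affine open subset of $\Div_\beta$, after twisting by any character of $\bT$. Since $R\Gamma$ turns increasing unions of open substacks into limits, transfinite induction shows that $\PT_n$ and $\cP_n$ have the same equivariant pushforward. That of $\cP_n$ is
\[ \bigoplus_{j\ge0}R\supp_*\Big(\cM_{\beta,n},\ \cL_w\otimes\cA\otimes\operatorname{Sym}^j\big(\textstyle\bigoplus_iu_i\,R\Hom_\pi(G,\cE)^\vee\big)\Big). \]
The $j$-th summand is symmetric of degree $j$ in $u$. Scalar automorphisms of $E$ act on the complex in the $j$-th summand with weight $-kn-j+\text{const}$. So at most one $j$ contributes for each $n$, and none does for $n\gg0$. Setting $u=0$ retains the summand $j=0$.
\end{proof}

\section{A sum over partitions}

\subsection{Definitions}

Let $t_a=e^{-\eps_a}$ for $a=1,2$, and put
\[ c_1=\eps_1+\eps_2,\quad c_2=\eps_1\eps_2,\quad \fp=(1-t_1)(1-t_2),\quad \alpha_i=u_ie^{-x_i},\quad \Lambda=e^{-\sum x_i}. \]
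Let $P(z)=\prod_i(z-u_i)$. For a sum of monomials $V=\sum n_ee$, write $V^*=\sum n_ee^{-1}$ and $\wedge V=\prod(1-e)^{n_e}$.

Let $\lambda$ be a $k$-tuple of partitions. To the box $(a,b)$ of $\lambda_i$, with $a,b\ge1$, attach the monomial $z_\square=\alpha_it_1^{-a}t_2^{-b}$. Define
\begin{gather*}
E_\lambda=\sum_i(u_i-\alpha_i)+\fp\sum_{\square\in\lambda}z_\square,\qquad I_\lambda=\sum_iu_i-E_\lambda,\\
\mathsf T_\lambda=\frac{I_\lambda^*E_\lambda-I_\emptyset^*E_\emptyset}{\fp},\qquad Z_\lambda=\frac{\prod_{\square}qz_\square^{-k}}{\wedge\mathsf T_\lambda^*}.
\end{gather*}
Let $\langle f\rangle=\sum_\lambda Z_\lambda f(E_\lambda)/\sum_\lambda Z_\lambda$, and put
\begin{equation}\label{E:PhiPsi}
\Phi^+=c_2\log\sum_\lambda Z_\lambda,\qquad \Psi=c_2\log\Big\langle\exp\Big(c_2^{-1}\sum_\nu s_\nu f_\nu\Big)\Big\rangle .
\end{equation}
If $\lambda_i\ne\emptyset$, then $Z_\lambda$ has the factor $1-e^{-x_i}$. So $\Phi^+$ vanishes at $x=0$. Homogeneity gives $\theta_u\Phi^+=-k\theta_q\Phi^+$, where $\theta_u=\sum u_i\,\partial/\partial u_i$.

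We also need a contribution from the divisors alone. Let $\mathsf D=\sum_j\td_j(c_1,c_2)\,\partial_y^j$. By Grothendieck--Riemann--Roch, for any line bundle $\mathcal N$ and function $\phi$, the sum of $\phi''$ over the equivariant Chern roots of $R\pi_*\mathcal N$ is $\pi_*(\mathsf D\phi)(c_1(\mathcal N))$. Choose $\phi_1,\phi_2$ with $\phi_1''=\log q-ky$ and $\phi_2''=\log(1-e^{-y})$, and put
\[
\Phi^0=\sum_i\big(\mathsf D\phi_1(\log u_i)-\mathsf D\phi_1(\log\alpha_i)\big)+\sum_{i\ne j}\Big(\mathsf D\phi_2\big(\log\tfrac{\alpha_j}{\alpha_i}\big)-\mathsf D\phi_2\big(\log\tfrac{u_j}{\alpha_i}\big)\Big).
\]

\subsection{Universality}

Write $E_\lambda=\sum_i u_iE_i$. In the first claim below, the $f_\nu$ may be any power series in the homogeneous components of the $E_i$.

\begin{prop}\label{P:universal}
The series $\Phi^+$ and $\Psi$ are power series in $x,c_1,c_2,s,q$. Up to any fixed order in $s$, the series $\cI$ attached to $\exp(\sum s_\nu\cA_\nu)$ satisfies
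\begin{equation}\label{E:localized}
\tau\,\cI(q,u)=q^{-\xi\beta}\sum_{\beta_\bullet}\add_*\Big(\exp\pi_*\Big(m\sum x_j+\Phi^0+\Phi^++\Psi\Big)\td(T^\vir)\cap[\Div_{\beta_\bullet}]^\vir\Big).
\end{equation}
On the right, $s$ is replaced by $\hat s$ and $u$ by $ue^\gamma$, where $\gamma=c_1(G)+\xi$.
\end{prop}

\begin{proof}
A $\bT$-fixed pair is a direct sum of $k$ pairs with one section each. By \cite[Prop.~B.8]{PT} and \cite{KT}, the fixed locus is the union, over $\beta_\bullet$ and $n_\bullet$, of the zero schemes of the tautological sections of $\bigoplus_i\cO(\cC_i)^{[n_i]}$ on $\Div_{\beta_\bullet}\times\prod_iS^{[n_i]}$. If $\mathsf I_i$ are the universal ideal sheaves, then in $K$-theory
\[ \cE=\sum_iu_iG\otimes\big(1-\cO(-\cC_i)\otimes\mathsf I_i^\vee\big). \]
The virtual tangent bundle is $R\Hom_\pi(\mathbf G-\cE,\cE)$. Its fixed part is
\[ T^\vir_{\Div_{\beta_\bullet}}+\sum_i\big(T_{S^{[n_i]}}-\cO(\cC_i)^{[n_i]}\big). \]
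The virtual class of a projective scheme depends only on the scheme and the $K$-class of its virtual tangent bundle \cite{Si}. So the virtual class of the fixed locus pushes forward to the Euler class of $\bigoplus\cO(\cC_i)^{[n_i]}$. Virtual localization \cite{Qu} and virtual Riemann--Roch \cite{FG} now express $\tau\cI$ as a sum of pushforwards from the spaces $\Div_{\beta_\bullet}\times\prod S^{[n_i]}$.

The sheaf $\cE$ has rank $0$ and first Chern class $\sum x_j$. Hence $q^n\ch\cL_w$ is $q^{-\xi\beta}\exp\pi_*(m\sum x_j)$ times the corresponding expression for $w=k[\cO_S]$, with $\ch(\cE)$ replaced by $\ch(\cE)e^\xi$. Likewise $s_\nu\ch\cA_\nu=\pi_*(\hat s_\nu f_\nu(\ch(\cE)e^\xi))$. For $n_\bullet=0$ and $s=0$, the line bundle and the virtual normal bundle contribute the further factor $\exp\pi_*\Phi^0$.

Remove these factors and the Todd class of $\Div_{\beta_\bullet}$. What remains of the integrand is a universal series in classes $\pi_*(ab)$, where $a$ is a polynomial in the Chern classes of the $\mathsf I_i$ and $b$ is a monomial in $x,\gamma,c_1,c_2,\hat s$. A product of $r$ such classes is a pushforward along $S^r$. The recursion in the proof of \cite[Prop.~3.1]{EGL}, applied to each Hilbert scheme in turn, replaces $\prod S^{[n_i]}\times S^r$ by $S^{r+\sum n_i}$. It replaces the product of the classes $a$ by a universal polynomial in diagonals and Chern classes of $S$, and it commutes with the projection to $S^r$. Therefore the sum over $n_\bullet$ is a universal series $\mathbf Z$ in the classes $\pi_*M$, where $M$ runs over the monomials in $x,\gamma,c_1,c_2,\hat s$.

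The recursion uses only proper pushforwards along natural maps. It is therefore valid equivariantly on a disjoint union of copies of $\bC^2$, with independent values of $\eps_1,\eps_2,x,\gamma,\hat s$ on each copy. There $\pi_*M$ is the sum of $M/c_2$ over the copies. By localization, $\mathbf Z$ is the product over the copies of $\exp((\Phi^++\Psi)/c_2)$, evaluated at $ue^\gamma$. Any finite set of these power sums is algebraically independent when there are enough copies. So $\log\mathbf Z$ is additive, and hence linear: $\log\mathbf Z=\sum_M a_M\pi_*M$. Taking one copy gives $\Phi^++\Psi=\sum_Ma_MM$, which proves both claims.
\end{proof}

\subsection{Loop equations}

Let $L(z)=-\log\wedge(E_\lambda/z)$. It is holomorphic outside small discs around the $u_i$, with $L(\infty)=0$ and $L(0)=\log\Lambda$. If $E_\lambda=\sum n_ee$, integration by parts gives $\sum n_e\phi(\log e)=\oint\phi'L\,dy$. In particular,
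\begin{equation}\label{E:moments}
\oint_iL\,dy=x_i,\qquad \psi^lE_\lambda=l\oint z^lL\,dy,\qquad \theta_q\Phi^+\equiv\oint y\langle L\rangle\,dy.
\end{equation}
\emph{Here and below, $\equiv$ means equality up to terms independent of $q$.} Adding $\fp z$ to $E_\lambda$ changes $L(z')$ by
\[ \varphi(z,z')=-\log\wedge(\fp z/z')=c_2\frac{zz'}{(z-z')^2}+O(3), \]
where $O(3)$ denotes terms of degree $\ge3$ in $c_1,c_2$.

\begin{lem}\label{L:loop}
For $z_1,\dots,z_n$ outside the discs, each $q$-coefficient of
\begin{equation}\label{E:loop}
\Big\langle P(z)e^{L(z)}\prod_aL(z_a)+q\Lambda\,e^{-L(e^{-c_1}z)}\prod_a\big(L(z_a)+\varphi(z,z_a)\big)\Big\rangle
\end{equation}
is holomorphic for $z$ in the discs.
\end{lem}

\begin{proof}
One has $Pe^L=z^k\wedge(I_\lambda/z)$, and
\[ I_\lambda=\sum_{\square\text{ addable}}t_1t_2z_\square-\sum_{\square\text{ removable}}z_\square . \]
So the first term of \eqref{E:loop} has simple poles at the removable boxes, and the second at the addable boxes. Let $\lambda^+$ be obtained from $\lambda$ by adding $\square$. Then
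\[ \mathsf T_{\lambda^+}^*-\mathsf T_\lambda^*=I_{\lambda^+}/z_\square-t_1t_2z_\square E_\lambda^*. \]
Each of $I_{\lambda^+}/z_\square$ and $t_1t_2z_\square E^*_\lambda$ contains the monomial $1$ with coefficient $-1$. Since $E_\lambda$ has rank $0$ and determinant $\Lambda^{-1}$, we have $\wedge(zE_\lambda^*)=\Lambda e^{-L(z)}$. Using $(1-z/z_\square)/(1-z_\square/z)\to-1$, we obtain
\[ \frac{Z_{\lambda^+}}{Z_\lambda}=-\lim_{z\to z_\square}\frac{q\Lambda\,e^{-L_\lambda(t_1t_2z)}}{P(z)e^{L_{\lambda^+}(z)}}. \]
Also $L_{\lambda^+}(z_a)=L_\lambda(z_a)+\varphi(z_\square,z_a)$. The residues therefore cancel in pairs.
\end{proof}

Until the end of Section \ref{S:solve}, we let $\zeta_0,\dots,\zeta_{k-1}$ denote the roots of $P-q$. More precisely, let
\[ \Omega=\{(\zeta,q)\in(\bC^*)^k\times\bC:\ \zeta_i\ne\zeta_j\text{ for }i\neq j\},\qquad P(z)=q+\prod_i(z-\zeta_i). \]
The variety $\Omega$ is connected. Near $q=0$ it has coordinates $(u,q)$, with $\zeta_i=u_i+O(q)$. Let $o\in\Omega$ be the point where $q=1$ and the $\zeta_j$ are the roots of unity. At $o$ we have $P=z^k$.

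\begin{prop}\label{P:recursion}
Lemma \ref{L:loop} and the relations $\oint_iL\,dy=x_i$ determine the moments $W_n=\langle L(z_1)\cdots L(z_n)\rangle$ recursively. Each coefficient of $W_n$ in $x,c_1,c_2$ is a polynomial in the $(z_a-\zeta_i)^{-1}$ over $\bC[\Omega]$. Consequently \eqref{E:PhiPsi} and \eqref{E:moments} compute $\Psi$, and its coefficients lie in $\bC[\Omega]$.
\end{prop}

\begin{proof}
By Proposition \ref{P:universal}, the $n$-th cumulant of $L$ is divisible by $c_2^{n-1}$. Also $W_1$ vanishes at $x=0$. Hence $W_n$ has order $\ge n$ in $x,c_1,c_2$.

Expand the exponentials in \eqref{E:loop} and take the part of degree $d$. The terms containing no factor $L(z)$ are holomorphic in the discs. So the lemma expresses the principal parts of $(P(z)-q)W_{n+1}^{(d)}(z,z_1,\dots,z_n)$ through the $W_{n'}^{(d')}$ with $d'<d$, or with $d'=d$ and $n+1<n'\le d$. Since $W_{n+1}$ vanishes at $z=\infty$, this determines $W_{n+1}^{(d)}$ up to a sum $\sum_i r_i/(z-\zeta_i)$. The $r_i$ are fixed by $\oint_iW_{n+1}\,dy=x_iW_n$. These steps divide only by $\zeta_i$ and $\zeta_i-\zeta_j$. The claim follows by induction on $d$ and descending induction on $n$.
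\end{proof}

\begin{rem}
Take $c_2=0$ and $t=e^{-c_1}$. At $o$, the substitution $e^{\langle L\rangle}=\prod_j(z-tz_j)/(z-z_j)$ turns the case $n=0$ of Lemma \ref{L:loop} into $z_j^k=\prod_{l\ne j}(tz_j-z_l)/(z_j-tz_l)$. These are Bethe equations of the kind that appear in (C). We do not use this.
\end{rem}

\section{The Verlinde formula}\label{S:solve}

\subsection{The spectral curve}

We extend Section \ref{S:series} to all of $\Omega$. Let $\Lambda$ be near $1$, and let $T$ be a monic polynomial near $P+q$ with $T(0)=\Lambda P(0)+q$. Put
\[
D=T^2-4q\Lambda P,\quad \vartheta=q-\Lambda P(0),\quad \kappa_i=\frac{\zeta_i}q\frac{dP}{dz}(\zeta_i),\quad r(z,z')=\Big(1-\frac z{z'}\Big)\Big(1-\frac{z'}z\Big).
\]
Note that $D(0)=\vartheta^2$. On the complement in $\bP^1$ of small discs around the $\zeta_i$, let $Y$ be the solution near $1$ of
\[ PY+q\Lambda/Y=T. \]
Then $Y(\infty)=1$, $Y(0)=\Lambda$ and $\sqrt D=PY-q\Lambda/Y$. At $\Lambda=1$, $T=P+q$ we have $\delta\log Y=(\delta T-q\,\delta\Lambda)/(P-q)$, and the numerator is an arbitrary polynomial of degree $<k$. So the periods $x_i=\oint_i\log Y\,dy$ are local coordinates, with $\sum x_i=-\log\Lambda$. Define $e_i,\fq_{ij},\cJ,Q_{ij},J,\Delta$ as in Section \ref{S:series}.

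For $q\ne0$, take the discs small enough to exclude the zeros of $P$, and put $p=\log Y+\frac12\log(P/q\Lambda)$. Then
\[ 2\cosh p=T/\sqrt{q\Lambda P},\qquad 2\sinh p=\sqrt D/\sqrt{q\Lambda P}. \]
In each disc we use the branch of $p$ near $0$. It is \emph{odd}, meaning that it is $\sqrt D$ times a single-valued function on the disc. Let $b_i^\pm$ be the zeros of $D$ near $\zeta_i$, and put $\omega_i=(\log b_i^+-\log b_i^-)^2$.

\begin{lem}\label{L:degenerate}
The functions $\omega_i/qx_i$, $\fq_{ii}/\omega_i$ and $\fq_{ij}$ for $i\neq j$ are holomorphic and invertible near $\Omega\times\{x=0\}$. On the loci $x=0$ and $q=0$, the polynomial $D$ is a square, with roots $n_i=\zeta_i$ and $n_i=\alpha_i$ respectively. On both loci
\[ \fq_{ij}=r(n_i,n_j)\quad(i\ne j),\qquad \fq_{ii}/\omega_i=-1/16. \]
To leading order, $\omega_i=-16x_i/\kappa_i$ as $x\to0$, and $\omega_i=16q\Lambda P(\alpha_i)/T'(\alpha_i)^2$ as $q\to0$.
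\end{lem}

\begin{proof}
In the $j$-th disc let $y_0$ be the midpoint of the $\log b_j^\pm$, and let $R=\sqrt{(y-y_0)^2-\omega_j/4}$. For $q\ne0$ we have $p=gR$ with $g$ holomorphic, so
\begin{equation}\label{E:width}
x_j=-\tfrac18\,g(y_0)\,\omega_j+O(\omega_j^2).
\end{equation}
At $x=0$ one has $g(y_0)=\kappa_j/2$. For $q=0$ we have $D=T^2$ and $Y=T/P$, so $T=\prod(z-\alpha_i)$. Thus $\omega_j$ is divisible by $qx_j$, and the quotient at $x=0$ is $-16/P'(\zeta_j)$. Solving $D=0$ to first order gives the expansion as $q\to0$.

Next, $\frac12d\log e_i=(\partial_iT+T/2)\,dy/\sqrt D$ has period $\delta_{ij}$ around the $j$-th disc. Subtracting $\delta_{ij}\,dy/R$ and integrating from a branch point gives
\[ e_i=C_{ij}\Big(\frac{y-y_0+R}2\Big)^{2\delta_{ij}}e^{g_1R}, \]
where $g_1$ is holomorphic in the disc and $C_{ij}$ is an invertible holomorphic function of the parameters. So $\fq_{ij}=C_{ij}(\omega_j/16)^{\delta_{ij}}$. When $D$ is a square, comparing residues gives $e_i=r(z,n_i)$. Then $C_{ii}=-1$, and $C_{ij}=r(n_i,n_j)$ for $i\neq j$.
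\end{proof}

In particular, the Taylor coefficients of $Q_{ij},J,\Delta$ are holomorphic on all of $\Omega$.

From now on $q$ is small and nonzero, and a dot denotes $\theta_q$ at fixed $u$ and $x$. Put $\mu(x)=\oint yp\,dy$. The function $\dot p+\frac12=\theta_q\log Y$ is holomorphic outside the discs, vanishes at $0$ and $\infty$, and has no periods. So $\dot p$ has a primitive $\Sigma$ such that $\Sigma+y/2$ is holomorphic outside the discs and takes opposite values at $0$ and $\infty$. In the $j$-th disc, $\Sigma$ is a constant $\Sigma_j$ plus an odd function.

\begin{lem}\label{L:rauch}
One has $\partial_i\partial_j\mu=-\theta_q\log\fq_{ij}$. In particular $\fq_{ij}=\fq_{ji}$.
\end{lem}

\begin{proof}
The residues of $(\Sigma+y/2)\,\partial_jp\,dy$ at $0$ and $\infty$ cancel. The function $(\Sigma-\Sigma_l)\,\partial_jp$ is holomorphic in the $l$-th disc. Hence $\Sigma_j=-\frac12\partial_j\mu$.

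The functions $\frac12\theta_q\log e_i$ and $\partial_i\Sigma$ have the same derivative, and each takes opposite values at $0$ and $\infty$. So they are equal. Differentiation in a parameter preserves oddness, so comparing their even parts at $b_j^\pm$ gives $\frac12\theta_q\log\fq_{ij}=\partial_i\Sigma_j$. This proves the formula. The symmetry follows because it holds at $q=0$.
\end{proof}

\subsection{Solving the loop equations to second order}

Write $W=\langle L\rangle$, and write the covariance of $L(z)$ and $L(z')$ as $-c_2\Gamma(z,z')+O(3)$. Higher cumulants are $O(3)$. So the case $n=0$ of Lemma \ref{L:loop} reads
\begin{equation}\label{E:baxter}
Pe^{W(y)}+q\Lambda e^{-W(y-c_1)}=Te^{c_2\Gamma(z,z)/2}+O(3),
\end{equation}
where $T$ is monic of degree $k$ with $T(0)=\Lambda P(0)+q$. In particular $W=\log Y$ when $c_1=c_2=0$.

We will see that the coefficients of $1,c_1,c_1^2,c_2$ below are convergent series in $x$. To prove identities between them, we may thus assume that all $x_i$ are small and nonzero, so that $D$ has simple zeros.

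\begin{lem}\label{L:bergman}
Near a zero $b$ of $D$, with $t=y-\log b$, one has $\Gamma(z,z)=\frac1{16t^2}+\frac{\Gamma_b}t+O(1)$, and
\[ \sum_b\Gamma_b\,\theta_q\log b=\theta_q\Big(\tfrac12\log\cJ-\tfrac1{16}\log\Disc D+\tfrac18\log\vartheta\Big). \]
\end{lem}

\begin{proof}
Let $B_0=zz'/(z-z')^2$. Subtract $W(z')$ times the case $n=0$ of \eqref{E:loop} from the case $n=1$, and take the coefficient of $c_2$. This shows that $-\sqrt D\,\Gamma+(q\Lambda/Y)B_0$ is holomorphic in the discs. Since $2q\Lambda/Y=T-\sqrt D$, so is $\sqrt D\,(\Gamma+B_0/2)$. Moreover $\Gamma$ is holomorphic outside the discs, vanishes at $0$ and $\infty$, and has no periods.

These conditions have a unique solution, which is holomorphic in $x$. Indeed, the conditions other than the periods prescribe $\sqrt D\,(\Gamma+B_0/2)$ up to a polynomial of degree $<k$, and the periods fix that polynomial. Let $B$ be the fundamental bidifferential of the double cover, normalized on the cycles around the discs. The sum of $B$ over the two sheets is $B_0\,dy\,dy'$, so $B/dy\,dy'-B_0$ satisfies the conditions. Hence $\Gamma\,dy\,dy'=B-dz\,dz'/(z-z')^2$.

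On the diagonal this gives
\[ z^{-2}\Gamma(z,z)=\frac1{16(z-b)^2}+\frac{S_B(b)}{24(z-b)}+O(1), \]
where $S_B(b)$ is the Bergman projective connection in the coordinate $\sqrt{z-b}$. So $\Gamma_b=\frac1{16}+\frac b{24}S_B(b)$. The formula for the Bergman tau function of a hyperelliptic curve \cite{KK, KoK} states that
\[ -\tfrac1{12}S_B(b)=\frac{\partial}{\partial b}\log\big(\det A\cdot(\Disc D)^{1/8}\big),\qquad A=\Big(\oint_i\frac{z^{l}\,dy}{\sqrt D}\Big)_{1\le i,l<k}. \]
At fixed $\Lambda$ we have $A_{il}=\partial x_i/\partial T_l$, so $\det A=\pm\cJ^{-1}$. Finally, $\prod b=\vartheta^2$.
\end{proof}

A tilde will denote the result of substituting $ue^{-c_1/2}$ for $u$.

\begin{prop}\label{P:derivative}
Let $a_i=x_i+c_1/2$. Modulo $O(3)$,
\[
\theta_q\tilde\Phi^+\equiv\mu(a)-\frac{c_1}2\log\vartheta(a)+\theta_q\Big(\frac{c_2}2\log\cJ+\frac\sigma8\log\Disc D+\chi\log\vartheta\Big).
\]
\end{prop}

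\begin{proof}
\emph{Step 1: expansion of $W$.} Write $\eps=c_1$, $\Lambda_a=e^{-\sum a_i}$ and $\ell=\frac12\log P$. The substitution replaces $P(y)$ by $e^{-k\eps/2}P(y+\eps/2)$ in \eqref{E:baxter}, and it gives $\tilde T(0)=\Lambda_aP(0)+q$. So $(\Lambda_a,\tilde T)$ is a member of our family of curves for the original $P$. Let $a'$ be its periods, and let $Y,p,D$ refer to this curve. Put
\[ \hat p(y)=\tilde W(y-\tfrac\eps2)-\tfrac{k\eps}2+\ell+\tfrac\eps2\ell'-\tfrac12\log(q\Lambda_a). \]
Modulo $O(3)$, equation \eqref{E:baxter} becomes
\[ e^{\hat p(y+\eps/2)}+e^{-\hat p(y-\eps/2)}=2\cosh p\cdot\exp\big(\tfrac18\eps^2\ell''+\tfrac12c_2\Gamma(z,z)\big). \]
The left-hand side is $2e^{\eps\hat p'/2}\cosh(\hat p+\eps^2\hat p''/8)$. Solving order by order gives
\[ \hat p=p-\tfrac\eps2(\log\sinh p)'+U,\qquad U=\eps^2U_1+c_2U_2, \]
where
\[
U_1=\frac{p''}8+\frac{p''}{4\sinh^2p}-\frac{3p'^2\cosh p}{8\sinh^3p}+\frac{\ell''}8\coth p,\qquad U_2=\frac12\Gamma(z,z)\coth p.
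\]
Equivalently,
\begin{equation}\label{E:W}
\tilde W(y-\tfrac\eps2)=\log Y-\tfrac\eps4\big(D'/D-2k\big)+U.
\end{equation}
The function $U$ is odd. By \eqref{E:W}, it is holomorphic outside the discs and vanishes at $0$ and $\infty$.

Taking periods in \eqref{E:W} gives $a_i'=a_i-\oint_iU\,dy$. Put $U^\circ=U-\sum_i(\oint_iU\,dy)\,\partial_ip$. This is odd, has no periods, and vanishes at $0$ and $\infty$. Since $\prod b=\vartheta^2$, equation \eqref{E:moments} gives
\[ \theta_q\tilde\Phi^+\equiv\mu(a)-\tfrac\eps2\log\vartheta(a)+\oint yU^\circ dy. \]
The form $(\Sigma+y/2)U^\circ dy$ is holomorphic outside the discs. Hence
\[ \oint yU^\circ dy=-2\oint\Sigma\,U^\circ dy=-2\sum_j\sum_{b=b_j^\pm}\Res_b\,(\Sigma-\Sigma_j)\,U\,dy. \]

\emph{Step 2: residues at the branch points.} Near $b$ write $t=y-\log b$, $p=Mt^{1/2}(1+M_1t+\cdots)$ and $\dot y=\theta_q\log b$. Then
\begin{align*}
\Sigma-\Sigma_j&=-M\dot y\,t^{1/2}+\big(\tfrac23\dot M-MM_1\dot y\big)t^{3/2}+\cdots,\\
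U_1&=-\frac5{32M}t^{-5/2}+\Big(\frac{M_1}{32M}-\frac M{96}\Big)t^{-3/2}+\cdots,\\
(\Sigma-\Sigma_j)\coth p&=-\dot y+\big(\tfrac23\dot M/M-\tfrac13M^2\dot y\big)t+\cdots.
\end{align*}
Define
\[ N_1=\sum_b\frac{2\dot M}M,\qquad N_2=\sum_b\Big(\frac{2\dot M}M-4M_1\dot y-\frac23M^2\dot y\Big),\qquad N_3=\sum_bM^2\dot y. \]
Multiplying the expansions gives
\begin{equation}\label{E:residues}
\oint yU^\circ dy=c_1^2\Big(\frac{N_1}{24}+\frac{N_2}{16}+\frac{N_3}{48}\Big)+c_2\Big(\sum_b\Gamma_b\dot y-\frac{N_1}{48}+\frac{N_3}{48}\Big).
\end{equation}

\emph{Step 3: evaluation.} Let $f=\sinh^2p=D/4q\Lambda P$ and $N_0=\theta_q\log\prod_iT(u_i)$. We have $f'(b)=M^2$ and $\prod_bP(b)=\prod_iT(u_i)^2$. Therefore
\[ N_1\equiv\theta_q\log(\vartheta^2\Disc D)-2N_0. \]
From $f=M^2t+(2M_1M^2+M^4/3)t^2+\cdots$ we get
\[ N_2=\sum_b\Res_b\,(\dot f'/f)\,dy,\qquad N_3=-4\sum_b\Res_b\,p'\dot p\,dy. \]
Both forms are rational in $z$, with constant residues at $0$ and $\infty$. Their only other poles are the $u_i$. Since $Y(u_i)=q\Lambda/T(u_i)$, the residues there are $1-2\dot T/T$ and $\frac14-\frac12\dot T/T$ respectively. By the residue theorem, $N_2\equiv2N_0$ and $N_3\equiv-2N_0$.

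So $N_0$ cancels from both brackets in \eqref{E:residues}. With Lemma \ref{L:bergman}, what remains is $\theta_q$ of
\[ c_1^2\big(\tfrac1{24}\log\Disc D+\tfrac1{12}\log\vartheta\big)+c_2\big(\tfrac12\log\cJ-\tfrac1{12}\log\Disc D+\tfrac1{12}\log\vartheta\big).\qedhere \]
\end{proof}

\subsection{Integration in $q$}

For a series $\Upsilon(x,c_1,c_2)$, define its \emph{symbol} $[\Upsilon](x)$ to be the part of $\Upsilon(x+\beta,c_1,c_2)$ of degree $2$ in the formal variables $\beta_i,c_1,c_2$. The symbol determines $\Upsilon$ modulo $O(3)$ and modulo terms of degree $\le1$. Both kinds of terms are killed by $\pi_*$. Let $\tilde\Phi=\tilde\Phi^0+\tilde\Phi^+$.

\begin{prop}\label{P:closed}
The series $\tilde\Phi$ has no constant term, and:
\begin{enumerate}
\item Its linear part is $\sum_i\mathsf w_ix_i$, where $\theta_u\mathsf w_i=\log(q/\zeta_i^k)$.
\item Its quadratic part is
\[ \sum_i\frac{x_i(x_i-c_1)}2\log\kappa_i-\sum_{i<j}x_ix_j\log r(\zeta_i,\zeta_j)-\frac{c_1}2\sum_ix_i\log\frac q{\zeta_i^k}. \]
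\item The sum of its terms of degree $\ge3$ has symbol
\[ -\frac12\sum_{i,j}v_iv_j\log Q_{ij}+\frac{c_2}2\log J+\frac\sigma8\log\Delta+\Big(\chi-\frac{c_1v}2\Big)\log\frac{\vartheta(x)}{\vartheta(0)}. \]
\end{enumerate}
\end{prop}

\begin{proof}
At $x=0$ we have $\partial_ip=\frac12(z+\zeta_i)/(z-\zeta_i)$, so $\partial_i\mu(0)=\log\zeta_i$. Since $\theta_q\Phi^+$ vanishes at $q=0$, its linear part is $\sum x_i\log(\zeta_i/u_i)$. Now (1) follows from $\theta_u\Phi^+=-k\theta_q\Phi^+$ and the definition of $\Phi^0$.

Put
\[ \Xi=-\frac12\sum_{i,j}v_iv_j\log\fq_{ij}+\frac{c_2}2\log\cJ+\frac\sigma8\log\frac{\Disc D}{\Lambda^k}+\Big(\chi-\frac{c_1v}2\Big)\log\vartheta. \]
We have $\partial_i\log\vartheta=\theta_q\log\vartheta-1$. So Proposition \ref{P:derivative} and Lemma \ref{L:rauch} give $\theta_q[\tilde\Phi^+]\equiv\theta_q\Xi$. Let $\Xi_0$ be obtained from $\Xi$ by replacing the argument of each logarithm by its leading term as $q\to0$. Both $[\tilde\Phi^+]$ and $\Xi-\Xi_0$ are power series in $q$ with no constant term. Therefore
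\begin{equation}\label{E:Xi}
[\tilde\Phi^+]=\Xi-\Xi_0.
\end{equation}

Write $\propto$ for equality up to a factor independent of $x$, and $r_{ij}=r(\alpha_i,\alpha_j)$. By Lemma \ref{L:degenerate}, the leading terms satisfy $\fq_{ij}=r_{ij}$ for $i\neq j$, $\vartheta\propto\Lambda$, and
\[
\prod_j\fq_{ij}\propto e^{kx_i}P(\alpha_i),\qquad \cJ^2\propto\Disc T\propto\Lambda^{k-1}\prod_{i<j}r_{ij},\qquad \frac{\Disc D}{\Lambda^k}\propto(\Disc T)^2\prod_iP(\alpha_i).
\]
Since $c_2+\sigma=4\chi$, we find, up to terms independent of $x$,
\[
\Xi_0=-\sum_i\chi(\beta_i)\log P(\alpha_i)+\sum_{i<j}\Big(\chi+\frac{(v_i-v_j)^2}2\Big)\log r_{ij}-\sum_ix_i\Big(k\chi+\frac{kv_i^2}2-\frac{c_1v}2\Big).
\]
On the other hand, the definition of $\Phi^0$ shows that $[\tilde\Phi^0]-\sum_i\chi(\beta_i)\log(1-e^{-x_i})$ equals
\[ -\sum_i\chi(\beta_i)\log P(\alpha_i)+\sum_{i\ne j}\chi(\beta_i-\beta_j)\log\Big(1-\frac{\alpha_i}{\alpha_j}\Big)-k\sum_ix_i\,\chi(-v_i), \]
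again up to terms independent of $x$. These two expressions agree. To see this, use $(1-\alpha_i/\alpha_j)/(1-\alpha_j/\alpha_i)\propto e^{x_j-x_i}$ and
\[ \sum_{i<j}(x_i-x_j)(v_i-v_j)=k\sum_ix_iv_i-v\sum_ix_i. \]
So $[\tilde\Phi]=\Xi+\sum_i\chi(\beta_i)\log(1-e^{-x_i})$ up to terms independent of $x$. This is (3).

For (2), evaluate \eqref{E:Xi} at $x=0$. Only terms involving $\beta$ matter, because $\tilde\Phi$ vanishes at $x=0$. Lemma \ref{L:degenerate} gives $\fq_{ii}/x_i=1/\kappa_i$ there, and
\[ \vartheta\prod_{j\ne i}r(\zeta_i,\zeta_j)=\pm q^2\kappa_i^2/\zeta_i^k. \]
It follows that the quadratic part of $\tilde\Phi^+$ is the expression in (2) minus its leading term as $q\to0$. That leading term is the quadratic part of $\tilde\Phi^0$, by the identity $\chi(\beta_i-\beta_j)-\chi(\beta_i)=\frac12\beta_j(\beta_j-c_1)-\beta_i\beta_j$.
\end{proof}

\subsection{Completing the proof of Theorems \ref{T:main} and \ref{T:AB}}

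Fix an order in $s$, and choose $G$ as in Proposition \ref{P:pairs}. Let $\gamma'=\gamma+c_1/2$. In \eqref{E:localized} we have $(\Phi^0+\Phi^+)(ue^\gamma)=e^{\gamma'\theta_u}\tilde\Phi$. By parts (1) and (2) of Proposition \ref{P:closed}, the terms of degree $2$, together with $q^{-\xi\beta}$, contribute the factor
\begin{equation}\label{E:prefactor}
\prod_i\zeta_i^{-c_1(w)\beta_i}\,\kappa_i^{g(\beta_i)-1}\,(q/\zeta_i^k)^{c_1(G)\beta_i}\prod_{i<j}r(\zeta_i,\zeta_j)^{-\beta_i\beta_j}.
\end{equation}
All the exponents here are integers.

The vector field $\theta_u$ rescales the coefficients of $P$ and fixes $q$. So it is holomorphic on $\Omega$, and it vanishes at $o$. By Proposition \ref{P:closed}, Lemma \ref{L:degenerate} and Proposition \ref{P:recursion}, the coefficients of $e^{\gamma'\theta_u}\tilde\Phi$ in degree $\ge3$ and all the coefficients of $e^{\gamma\theta_u}\Psi$ extend holomorphically to $\Omega$. Thus the right-hand side of \eqref{E:localized} is a finite linear combination of cycle classes, with coefficients that are meromorphic on $\Omega$ and have poles only along $q=0$.

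By Proposition \ref{P:pairs}, the left-hand side is a polynomial in $q^{\pm1}$ and the coefficients of $P$. The two sides have the same Laurent expansion along $q=0$, and $\Omega$ is connected. So they agree at $o$.

At $o$ the left-hand side is $\tau\,\cI(1,0)$, which is the class we want. On the right, $\kappa_i=k$ and $q=\zeta_i^k=1$, so \eqref{E:prefactor} is $\rho(\beta_\bullet)$. Every other term involving $\theta_u$ vanishes, and $\vartheta=1$ for all $x$. Part (3) of Proposition \ref{P:closed} shows that $-\log Q_{ij}$ is a Hessian, so $F$ exists. It also shows that the remaining part of $\tilde\Phi$ has the same symbol as \eqref{E:Phi}. This proves both theorems. \qed

\section{Applications}

\subsection{Semistable sheaves and the projective plane}

Let $\cM^{ss}_{\beta,n}\subset\cM_{\beta,n}$ be the stack of $H$-semistable sheaves.

\begin{prop}\label{P:ss}
Suppose that $c_1(w)$ is proportional to $H$ and that $kn+c_1(w)\beta=0$. Let $\cA$ be as in Proposition \ref{P:pairs}, of weight $0$ for scalar automorphisms. Then for $l\gg0$,
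\[ R\Gamma(\cM_\beta,\cL_{lw}\otimes\cA)\cong R\Gamma(\cM^{ss}_{\beta,n},\cL_{lw}\otimes\cA). \]
If $S=\bP^2$ and $\cA=\cO$, this holds for all $l\ge1$.
\end{prop}

\begin{proof}
The other components of $\cM_\beta$ contribute nothing, because scalars act on the complex with nonzero weight there. Consider the Harder--Narasimhan stratification of $\cM_{\beta,n}$ \cite[\S4.2]{HL}. Give the $i$-th graded piece, of class $\beta^{(i)}$, the rational weight $\varpi_i$ equal to its slope minus $n/H\beta$. Then $\cL_{lw}$ has weight $-lk\sum_i\varpi_i^2H\beta^{(i)}$, and
\[ \eta=\sum_{\varpi_i>\varpi_j}(\varpi_i-\varpi_j)\,\beta^{(i)}\beta^{(j)}. \]
Both $|\eta|$ and the weights of $\cA$ are at most a constant times $\max|\varpi_i|$. On an unstable stratum, $\max|\varpi_i|\ge(H\beta)^{-2}$. So Lemma \ref{L:quant} applies to every unstable stratum when $l\gg0$. On $\bP^2$ one has $\eta\ge0$, which gives the last claim.
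\end{proof}

Theorem \ref{T:AB} therefore also computes the indices of Atiyah--Bott classes on the semistable locus at large level.

\begin{proof}[Proof of Corollary \ref{C:P2}]
Suppose more generally that $H^1(\cO_S)=H^2(\cO_S)=0$. If $\Div_{\beta_j}$ is non-empty, it is a projective space. Let $h_j$ be its hyperplane class. The virtual tangent bundle is $\chi(\beta_j)\cO(1)-\cO$, and $x_j=\beta_j+h_j$. So $\pi_*\Phi=[\Phi](h)$, and \eqref{E:main} gives
\begin{equation}\label{E:pg0}
\chi(\cM_\beta,\cL_w)=\sum_{\beta_\bullet}\rho(\beta_\bullet)\Res_{x=0}\,e^{m\sum x_j}J^{c_2/2}\Delta^{\sigma/8}\prod_{i,j}Q_{ij}^{-v_iv_j/2}\prod_j\frac{dx_j}{(1-e^{-x_j})^{\chi(\beta_j)}}.
\end{equation}
On $\bP^2$ we have $c_2=3$ and $\sigma=1$. The semistable stack is smooth, with good moduli space $M(d,n)$. The corollary now follows from Proposition \ref{P:ss}.
\end{proof}

\subsection{Surfaces with a holomorphic two-form}

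Suppose that $H^1(\cO_S)=0$ and $p_g>0$, and write $K=K_S$. The class $[\Div_{\beta'}]^\vir$ vanishes unless $\beta'^2=\beta'K$ and $K-\beta'$ is effective or zero. In that case it is a zero-cycle, whose degree is the Seiberg--Witten invariant $\SW(\beta')$ \cite{DKO, CK}, \cite[\S6.3]{Mo}. For $0<i,j<k$ put
\[ \lambda=e^{-h/k},\qquad \sn_j=\sin\frac{\pi j}k,\qquad \cs_j=\cos\frac{\pi j}k,\qquad \varrho_j=\sqrt{1-\lambda\cs_j^2}, \]
\[
A_j=\frac{\varrho_j+\sqrt\lambda\,\sn_j}{\varrho_j-\sqrt\lambda\,\sn_j},\qquad
B_{ij}=\frac{\varrho_i\varrho_j-\sn_i\sn_j-(1-\lambda)\cs_i\cs_j}{\varrho_i\varrho_j+\sn_i\sn_j-(1-\lambda)\cs_i\cs_j}.
\]
Fractional powers are taken to be positive for small $h>0$. Recall that $v=\beta-kK/2$ and $v_j=\beta_j-K/2$.

\begin{thm}\label{T:SW}
Assume Hypothesis \ref{H:red}, that $\beta H>kKH$, and that $k$ divides $c_1(w)\beta$. Then
\begin{multline*}
\chi(\cM_\beta^\red,\cL_w)=k^{1-\chi}\big(2^{k-1}k^{k+1}\big)^{K^2/4}\sum_{\beta_1,\dots,\beta_{k-1}}\ \prod_{j>0}\SW(\beta_j)\,\zeta_j^{-c_1(w)\beta_j}\\
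\times\Res_{h=0}\frac{e^{mh}\,\lambda^{(k^2-1)\chi/2}}{(1-\lambda)^{\chi+v^2/2+(k-2)K^2/8}}\prod_{j>0}\varrho_j^{K^2/4}A_j^{-vv_j}\prod_{0<i<j}B_{ij}^{-v_iv_j}\,dh.
\end{multline*}
\end{thm}

\begin{proof}
In every decomposition some $\beta_i$ has degree greater than $KH$, so $H^2(\cO(\beta_i))=0$. Comparing virtual tangent bundles gives $[\Div_{\beta_\bullet}]^\red=[\Div_{\beta_i}]^\red\times\prod_{j\ne i}[\Div_{\beta_j}]^\vir$. If this class is nonzero, then $i$ is unique. By the symmetry $z\mapsto\zeta_1z$, we may take $i=0$ and multiply by $k$. As in \eqref{E:pg0}, the decomposition then contributes
\begin{equation}\label{E:onecut}
\rho(\beta_\bullet)\prod_{j>0}\SW(\beta_j)\,\Res_{h=0}\frac{e^{mh}\exp\big([\Phi](h,0,\dots,0)\big)}{(1-e^{-h})^{\chi(\beta_0)}}\,dh,
\end{equation}
with $v_j^2=K^2/4$ for $j>0$. If $\beta_0$ is not effective, then $\chi(\beta_0)\le0$ and the residue is zero. So the sum over $\beta_1,\dots,\beta_{k-1}$ is unrestricted. We now evaluate \eqref{E:units} at $x=(h,0,\dots,0)$. We write $\propto$ for equality up to a factor independent of $h$.

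\emph{The curve.} Define $\phi$ by $\sqrt\lambda\cosh\phi=\cosh(y/2)$, and let $\Lambda=\lambda^k$ and $T=2\sqrt{\Lambda z^k}\cosh k\phi$. This $T$ is a monic polynomial with constant term $1$. The polynomial $D$ has simple zeros where $\cosh^2(y/2)=\lambda$. It has double zeros at $y_j=2\mathrm i\theta_j$ for $j>0$, where $\cos\theta_j=\sqrt\lambda\,\cs_j$. So the periods are $(h,0,\dots,0)$. At the double zeros,
\[ p_j':=p'(y_j)=\frac{k\varrho_j}{2\sqrt\lambda\,\sn_j}. \]
By \eqref{E:width}, $\omega_j/x_j=-8/p_j'$ on this locus.

\emph{The Jacobian and the discriminant.} Let $V=\prod_{0<i<j}\sin(\theta_j-\theta_i)$. The factorization
\[ 4\Lambda\sinh^2p=(2\cosh y+2-4\lambda)\prod_{j>0}4\sinh^2\frac{y-y_j}2 \]
gives $\prod p_j'\propto\lambda^{-(k-1)^2/2}V^2$. From $\partial x_j/\partial T_l\propto\Lambda^{-1/2}e^{(l-k/2)y_j}/p_j'$ we get $J\propto\lambda^{(k-1)/2}V$. Multiplying the differences of the zeros of $D$ gives
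\[ (1-e^{-h})\Delta\propto\lambda^{-k^2}\cdot\lambda(1-\lambda)\cdot\lambda^{4(k-1)}\,V^8\Big/\prod p_j'. \]
Since $c_2=12\chi-K^2$ and $\sigma=K^2-8\chi$, it follows that
\begin{equation}\label{E:genusone}
J^{c_2/2}\big((1-e^{-h})\Delta\big)^{\sigma/8}\propto\Big(\frac{\lambda^{(k^2-1)/2}}{1-\lambda}\Big)^{\chi}\Big((1-\lambda)\prod p_j'\Big)^{K^2/8}.
\end{equation}

\emph{The periods.} The normalization of the curve is rational, with coordinate $X=e^{y/2+\phi}$ and involution $X\mapsto\bar X=e^{y/2-\phi}$. The $j$-th node has preimages $X_j^\pm=e^{\mathrm i(\theta_j\pm\pi j/k)}$. The forms $d\log e_j$ are determined by their residues, and so
\[
e_0=-\big(\sinh\tfrac y2+\sqrt\lambda\sinh\phi\big)^2,\qquad e_j=A_j\,e_0\,\frac{(X-X_j^+)(\bar X-X_j^-)}{(X-X_j^-)(\bar X-X_j^+)}.
\]
The first formula gives $\fq_{00}=1-\lambda$ and $\fq_{0j}=(1-\lambda)A_j$. The constant in the second is then fixed by $\fq_{j0}=\fq_{0j}$. Evaluating $e_j$ at $X_i^+$ gives $\fq_{ij}=(1-\lambda)A_iA_jB_{ij}$ for distinct $i,j>0$. Expanding it at $X_j^+$, where $\phi'^2-\frac14=(1-\lambda)/4\lambda\sn_j^2$, gives
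\[ \fq_{jj}/x_j\propto(1-\lambda)^2A_j^2/\lambda p_j'. \]
We substitute these values and \eqref{E:genusone} into \eqref{E:onecut}, and use $\lambda p_j'^2\propto\varrho_j^2$. This gives the stated integrand up to a constant.

\emph{The constant.} Let $\Pi=\prod_{0\le i<j}|\zeta_i-\zeta_j|^{-2v_iv_j}$. Using $\prod_{j\ne i}|\zeta_i-\zeta_j|=k$, the stated integrand has leading term
\[ (k/h)^{\chi(\beta_0)}\,(4^{k-1}k^2)^{-K^2/8}\,\Pi. \]
The same identity gives $|\rho(\beta_\bullet)|=k^{v_0^2/2+(2k-1)K^2/8}\,\Pi$. Since $\chi(\beta_0)=\chi+v_0^2/2-K^2/8$, the ratio of $|\rho(\beta_\bullet)|\,h^{-\chi(\beta_0)}$ to that leading term is $k^{-\chi}(2^{k-1}k^{k+1})^{K^2/4}$.
\end{proof}

\begin{ex}
For $k=2$ put $t=\sqrt\lambda$. The integrand in Theorem \ref{T:SW} is
\[ e^{mh}\,\frac{t^{3\chi}}{(1-t^2)^{\chi+(\beta-K)^2/2}}\Big(\frac{1+t}{1-t}\Big)^{(K/2-\beta_1)(\beta-K)}. \]
Up to a power of $t$, this is the function that appears in the formula of \cite{GKW} for rank two sheaves, as strange duality would predict.
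\end{ex}

\begin{ex}
On a K3 surface only $\beta_1=\dots=\beta_{k-1}=0$ contributes. The theorem gives $\binom{g+d_w}{g}$, where $g=g(\beta)$ and $d_w=km-k^2+1$. This is the known value for smooth moduli spaces \cite{GNY1}. On the stack of all pure sheaves it holds for every effective class with $k\mid c_1(w)\beta$, whether primitive or not.
\end{ex}

\begin{ex}
The proof of Theorem \ref{T:SW} determines the cubic part of $\Phi$. At $x=0$, for distinct $i,j>0$,
\begin{gather*}
\partial_0\log Q_{00}=\frac{k-1}{2k},\qquad \partial_0\log Q_{0j}=\partial_0\log Q_{jj}=\frac1k\Big(\frac1{2\sn_j^2}-1\Big),\qquad\partial_0\log Q_{ij}=-\frac1k,\\
\partial_0\log J=\frac{1-k^2}{6k},\qquad\partial_0\log\Delta=\frac{1-k}2.
\end{gather*}
Take $w=k[\cO_S]$ and $\beta=(2,3)$ on $\bP^1\times\bP^1$, so that non-integral curves have codimension $2$. Theorem \ref{T:main} says that $R\supp_*\cL_w$ has rank $k^2$ and degree $-k(k-1)(2k+5)/3$. This agrees with Yuan's computation for pencils of curves of genus two \cite{Yu}.
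\end{ex}

\end{document}
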